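\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Dp}{\mathbb D_0}
\newcommand{\bE}{\mathbb E}
\newcommand{\bL}{\mathbb L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Two Squares in Two Variables]{Two Squares Suffice for Non-negative
  Matrix Valued Trigonometric Polynomials in Two Variables}
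\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
  A non-negative matrix valued trigonometric polynomial in two
  variables of degree $(d_1,d_2)$ is proved to be a sum of two
  hermitian squares of analytic polynomials, each of degree at most
  $2d_2$ in the second variable.  Neither bound can be lowered.
\end{abstract}

\maketitle

\section{Introduction}

The Fej\'er-Riesz theorem says three things about a non-negative
trigonometric polynomial in one variable: it is a sum of hermitian
squares, one square is enough, and no increase in degree is needed.
In two variables the first statement is known to survive, even for
matrix coefficients.  This paper determines what becomes of the other
two.  One square is replaced by two, however large the polynomial, and
the degree in a chosen variable is at worst doubled.

A \emph{trigonometric polynomial} in two variables is a finite sum
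$Q(z,w)=\sum Q_{jk}z^jw^k$ with $j,k\in\mathbb Z$, the coefficients
being complex matrices of a fixed size.  Its \emph{degree} is
$(d_1,d_2)$, where $d_1$ and $d_2$ are the largest values of $|j|$ and
$|k|$ that occur.  It is \emph{analytic} if no negative powers occur,
and \emph{positive} if its values on the torus $\T^2$ are positive
semidefinite.  The \emph{rank} of $Q$ is the largest rank of these
values.  Set $Q^*=\sum Q_{jk}^*z^{-j}w^{-k}$.  A \emph{hermitian
  square} is a product $F^*F$ with $F$ analytic.  By stacking the
factors, an $n\times n$ polynomial is a sum of $m$ hermitian squares of
$n\times n$ polynomials exactly when it equals $F^*F$ for an analytic
$F$ with $mn$ rows.  Counting rows is thus a finer way of counting
squares.

The model result is the following; see \cite{Ros} for a proof which
also allows operator coefficients.

\begin{theorem}[Fej\'er-Riesz theorem]
  If $Q$ is a positive $n\times n$ trigonometric polynomial of degree
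  $d$ in one variable, then $Q=F^*F$ for an $n\times n$ analytic
  polynomial $F$ of degree $d$.
\end{theorem}

Polynomials with positive definite values are sums of hermitian squares
in any number of variables \cite{Dr04}.  Once zeros are allowed, the
dimension matters.  Scheiderer showed that positive scalar polynomials
are always sums of squares in two variables \cite{Sch06}, and not
always in three or more \cite{Sch00}.

The matrix problem in two variables was taken up by Dritschel
\cite{Dr25}.  The main theorem there states that a positive polynomial
of degree $(d_1,d_2)$ is a sum of at most $2d_2$ hermitian squares, with
factors of degree at most $2d_2-1$ in the second variable.  Dritschel,
Klep, McCullough and Vol\v{c}i\v{c} \cite{DKMV} later found a gap in
the proof, along with a $4\times4$ polynomial of degree $(1,1)$ for
which the degree bound fails.  They recovered the existence of a
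factorization from a theorem valid on all nonsingular compact real
affine surfaces.

\begin{theorem}[{\cite[Theorem~1.1]{DKMV}}]\label{thm:DKMV}
  Every positive matrix valued trigonometric polynomial in two
  variables equals $F^*F$ for some rectangular analytic polynomial $F$.
\end{theorem}

No bound is given there on the size or the degree of $F$.  For scalar
polynomials with $d_2=1$, two squares are known to be enough
\cite[Lemma~3.2]{Kn}, but a bound independent of the degree does not
seem to have been known even in the scalar case.  Experience with other
rings might suggest that there is none.  The \emph{Pythagoras number}
of a commutative ring is the least $m$ such that every sum of squares
is a sum of $m$ squares.  Choi, Dai, Lam and Reznick \cite{CDLR} proved
that it is finite for real affine curves and infinite for $\R[x,y]$,
and it is infinite for many other surfaces \cite{BGK}.  Denominators
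change the picture.  The field $\R(x,y)$ has Pythagoras number $4$
\cite{Pf,CEP}, and by a theorem of Kowalczyk \cite{Ko}, so does its
subring of fractions whose denominators have no real zeros.

On the torus it turns out that no denominators are needed.

\begin{theorem*}[Two square theorem]
  Let $Q$ be a positive $n\times n$ trigonometric polynomial in $(z,w)$
  of degree $(d_1,d_2)$ and rank $r$.  Then $Q=F^*F$ for an
  $(r+1)\times n$ analytic polynomial $F$ of degree at most $2d_2$ in
  $w$.  In particular,
  \[
    Q=F_1^*F_1+F_2^*F_2
  \]
  with $F_1,F_2$ analytic $n\times n$ polynomials of degree at most
  $2d_2$ in $w$.
\end{theorem*}

Each part of this is best possible.  For every $r\geq1$ there are
polynomials requiring $r+1$ rows.  For every $d_2\geq1$ there is a
$3\times3$ polynomial requiring degree $2d_2$, no matter how many rows
are used (Theorem~\ref{thm:sharp}).  The degree in $z$ cannot also be
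bounded in terms of $(d_1,d_2)$, by \cite[Corollary~5.5]{Sch05}, and for
the same reason the coefficients cannot be allowed to act on an infinite
dimensional space (see \cite{Dr25,DKMV}).  Among the consequences are a
determinant test for being a single square, the value $4$ for the
Pythagoras number of the coordinate ring of $\T^2$, and a solution of
the unitary completion problem in two variables.

The proof uses neither \cite{Dr25} nor Theorem~\ref{thm:DKMV}.  As in
\cite{DKMV}, it starts from a rational factorization $Q=X^*X$ and
repairs it along its poles.  The difference is that no rows are added in
the process.  A theorem of Pfister provides an $X$ with $r+1$ rows, and
a classical argument makes $X$ a polynomial of degree at most $d_2$ in
$w$.  The remaining poles lie on finitely many lines $z=a$ and
$z=1/\bar a$ with $|a|<1$.  They are removed by passing from $X$ to
$UX$, where $U$ is rational and unitary on $\T^2$.  Near a single line
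$z=a$, unitarity can be ignored.  There, an analysis of the partial
indices in a Birkhoff factorization shows that the pole can be removed
by a product of $d_2$ matrices, each of degree at most one in $w$.  An
interpolation theorem then replaces the factors by unitary ones which
work for all the lines at once and create no new poles.

This last step is where it matters that only one variable is left.  A
point $a$ of the disk and its reflection $1/\bar a$ are distinct, so
values can be prescribed at $a$ and unitarity merely dictates the values
at $1/\bar a$.  With three variables the poles would lie over curves,
and a curve may meet its reflection.

\section{Rational factorizations of trigonometric polynomials}
\label{sec:rational}

Write $\bL=\C(z)$ and $\bE=\C(z,w)$.  For a matrix $X$ over $\bE$, let
$X^*(z,w)$ be the conjugate transpose of $X(1/\bar z,1/\bar w)$.  On
$\T^2$ this is the pointwise adjoint, so $X^*X=0$ only if $X=0$.  A
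square matrix $U$ over $\bE$ is \emph{unitary} if $U^*U=1$.  For
$f\in\bE$, write $|f|^2=f^*f$, and call $f$ \emph{hermitian} if
$f=f^*$.  The hermitian elements form the field $\R(x,y)$, where
\begin{equation}\label{eq:cayley}
  x=i\,\frac{1+z}{1-z},\qquad y=i\,\frac{1+w}{1-w}.
\end{equation}
Note that
\begin{equation}\label{eq:cayley2}
  w=\frac{y-i}{y+i},\qquad \frac1{y+i}=\frac{1-w}{2i},\qquad
  \frac y{y+i}=\frac{1+w}2 .
\end{equation}

For $a\in\C\setminus\{0\}$, let $\cO_a\subset\bL$ be the ring of
functions with no pole at $a$, and $\ord_a$ the order of vanishing at
$a$.  A matrix $X$ over $\bL[w,w^{-1}]$ is \emph{regular at $a$} if its
entries lie in $\cO_a[w,w^{-1}]$.  In this case $X[a]$ denotes the
matrix over $\C[w,w^{-1}]$ obtained by setting $z=a$.  Evidently $X^*$
is regular at $a$ if and only if $X$ is regular at $1/\bar a$, and $X$
is a trigonometric polynomial if and only if it is regular at every
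$a\neq0$.  The \emph{exponents} of $X$ are the integers $k$ for which
$w^k$ has a nonzero coefficient in $X$.  Set $\Dp=\{a:0<|a|<1\}$.

\begin{lemma}\label{lem:circle}
  Let $F$ be a matrix over $\bL[w,w^{-1}]$ such that $F^*F$ is a
  trigonometric polynomial.  If $F$ and $F^*$ are regular at every point
  of $\Dp$, then $F$ is a trigonometric polynomial.
\end{lemma}

\begin{proof}
  Only points $a\in\T$ need checking.  If $F$ had a pole of order $m>0$
  at such a point, then $G=(z-a)^mF$ would be regular at $a$ with
  $G[a]\neq0$.  But $G[a]^*G[a]=(G^*G)[a]=0$.
\end{proof}

Positivity enters through the next theorem.  It combines Artin's theorem
that non-negative elements of $\R(x,y)$ are sums of squares with
Pfister's theorem that over this field, every form
$\langle1,f_1\rangle\otimes\langle1,f_2\rangle$ with $f_1f_2\neq0$
represents every nonzero sum of squares.  See \cite{Pf} or
\cite[Chapter~XI, \S4]{Lam}.

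\begin{theorem}[Pfister]\label{thm:pfister}
  If $f,g\in\R(x,y)$ are nonzero and non-negative wherever defined, then
  $g=u_1^2+u_2^2+f(u_3^2+u_4^2)$ for some $u_j\in\R(x,y)$.
  Equivalently, $g=|\alpha|^2+f|\beta|^2$ for some $\alpha,\beta\in\bE$.
\end{theorem}

\begin{lemma}\label{lem:field}
  Let $Q$ be a positive $n\times n$ trigonometric polynomial of rank
  $r$.  Then $Q=X^*X$ for an $(r+1)\times n$ matrix $X$ over $\bE$.  If
  $\det Q=|p|^2$ with $0\neq p\in\bE$, there is also such a
  factorization with $X$ of size $n\times n$.
\end{lemma}

\begin{proof}
  Diagonalizing the hermitian form $Q$ over $\bE$ gives
  $Q=C^*\diag(f_1,\dots,f_r)C$ with $C$ of size $r\times n$.  Each $f_j$
  is nonzero and of the form $u^*Qu$, and so is a non-negative element
  of $\R(x,y)$.  It is enough to find pairwise orthogonal columns
  $v_1,\dots,v_r\in\bE^{r+1}$ with $v_j^*v_j=f_j$, and to put
  $X=(v_1\ \cdots\ v_r)C$.

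  Suppose $v_1,\dots,v_{j-1}$ have been chosen, where $j\leq r$.  Their
  orthogonal complement has dimension at least two, so contains nonzero
  orthogonal vectors $u_1,u_2$.  Theorem~\ref{thm:pfister}, with
  $f=u_2^*u_2/u_1^*u_1$ and $g=f_j/u_1^*u_1$, gives $\alpha,\beta$ for
  which $v_j=\alpha u_1+\beta u_2$ is as required.

  Under the second hypothesis $r=n$, and $v_1,\dots,v_{n-1}$ can be
  chosen in $\bE^n$ in the same way.  Let $u\neq0$ be orthogonal to
  these and $V=(v_1\ \cdots\ v_{n-1}\ u)$.  Then
  $f_1\cdots f_{n-1}\,u^*u=|\det V|^2$ and
  $f_1\cdots f_n=|p/\det C|^2$, so $v_n=p\,u/(\det C\det V)$ satisfies
  $v_n^*v_n=f_n$.
\end{proof}

Denominators involving $w$ can be removed at no cost.  This is a
hermitian matrix form of Cassels' theorem \cite{Ca}.  The lattice
argument is a known one, related to Harder's theorem (compare
\cite[Chapter~VII]{LamS} and \cite{HS}), and is included for
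completeness.

\begin{theorem}\label{thm:cassels}
  Let $Q$ be a trigonometric polynomial of degree at most $d$ in $w$,
  and suppose $Q=X^*X$ for an $N\times n$ matrix $X$ over $\bE$.  Then
  $X$ may be replaced by an $N\times n$ matrix over $\bL[w]$ with
  exponents in $[0,d]$.
\end{theorem}

\begin{proof}
  The ring $\cA=\bL[y]$ is a principal ideal domain, is closed under the
  involution, and has fraction field $\bE$.  By a lattice is meant a
  module $\Lambda=V\cA^N$ with $V\in\GL_N(\bE)$.  Its dual is
  \[
    \Lambda^\#=\{v\in\bE^N:u^*v\in\cA\text{ for all }u\in\Lambda\}
    =(V^*)^{-1}\cA^N .
  \]
  Duality is an inclusion reversing involution on lattices, and so it
  interchanges sums and intersections.

  Put $Y=(y+i)^dX$.  By \eqref{eq:cayley2}, the entries of
  $Y^*Y=(1+y^2)^dQ$ lie in $\cA$ and have degree at most $2d$ in $y$.
  Choose $0\neq c\in\cA$ such that $cY$ has entries in $\cA$.  The
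  lattice $\Lambda_0=Y\cA^n+c^*\cA^N$ satisfies
  $\Lambda_0\subseteq\Lambda_0^\#$.  Hence for
  $\Lambda=\Lambda_0+(\Lambda_0^\#\cap\cA^N)$, the modular law gives
  \[
    \Lambda^\#=\Lambda_0^\#\cap(\Lambda_0+\cA^N)=\Lambda .
  \]

  Expand a nonzero column $v$ over $\bE$ in decreasing powers of $y$,
  and write the leading term as $\ell(v)y^{\deg v}$, with $\ell(v)$ a
  nonzero column over $\bL$.  Since $\ell(v)^*\ell(v)\neq0$,
  \begin{equation}\label{eq:deg}
    \deg(v^*v)=2\deg v .
  \end{equation}
  In particular, nonzero elements of $\Lambda$ have non-negative degree.
  Choose a basis $V=(v_1\ \cdots\ v_N)$ of $\Lambda$ minimizing
  $\sum\deg v_j$.  The vectors $\ell(v_j)$ are linearly independent over
  $\bL$.  Indeed, given a nontrivial relation $\sum c_j\ell(v_j)=0$, let
  $v_k$ have the largest degree among those $v_j$ with $c_j\neq0$.
  Replacing $v_k$ by $\sum c_jy^{\deg v_k-\deg v_j}v_j$ would give a
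  basis with a smaller sum.  Consequently $\deg\det V=\sum\deg v_j$.

  As $\Lambda=\Lambda^\#$, the matrix $V^*V$ is in $\GL_N(\cA)$, and so
  $\deg\det V=0$.  Thus every $v_j$ has degree $0$.  The entries of
  $V^*V$ then do not depend on $y$, and $V^*V=W^*W$ for
  $W=(\ell(v_1)\ \cdots\ \ell(v_N))$.  The columns of $Y$ lie in
  $\Lambda$, so $Y=VC$ with $C$ over $\cA$, and $Y^*Y=(WC)^*(WC)$.  By
  \eqref{eq:deg}, $WC$ is a polynomial of degree at most $d$ in $y$.  In
  view of \eqref{eq:cayley2}, $(y+i)^{-d}WC$ is the desired factor.
\end{proof}

\section{Partial indices}
\label{sec:indices}

Throughout this section $N\geq1$ and $a\in\Dp$ are fixed, $t=z-a$, and
``regular'' means regular at $a$.  The involution plays no part.  Set
$\cK_a=\GL_N(\cO_a[w,w^{-1}])$, and
\begin{equation}\label{eq:D}
  D=\begin{pmatrix}w1_s&0\\0&1_{N-s}\end{pmatrix},\qquad
  s=\lfloor N/2\rfloor .
\end{equation}

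Let $X$ and $Y$ be matrices over $\bL[w,w^{-1}]$, where $X$ has $N$ rows
and $Y$ has $N$ columns.  Say that $g\in\GL_N(\bL[w,w^{-1}])$
\emph{clears} $(Y,X)$ at $a$ if both $Yg^{-1}$ and $gX$ are regular.  The
same is then true of every element of $\cK_ag$.  The aim is to clear a
pair by a matrix of small degree and of a special form.  The first step
ignores degrees, and uses the device from Seshadri's proof \cite{Se}
that projective modules over a polynomial ring in two variables are
free.

\begin{lemma}\label{lem:clear}
  If $YX$ is regular, then $(Y,X)$ is cleared by an element of
  $\GL_N(\bL[w])$, and also by an element of $\GL_N(\bL[w^{-1}])$.
\end{lemma}

\begin{proof}
  By symmetry, only the first statement needs proof.  There exist
  $g\in\GL_N(\bL[w])$ and $m\geq0$ such that $X_1=gX$ and
  $Y_1=t^mYg^{-1}$ are regular; for instance, $g$ can be a power of $t$.
  Choose these with $m$ least, and suppose $m>0$.  Then
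  $Y_1[a]X_1[a]=0$.  Row reduction over $\C[w]$, applied to $X_1[a]$
  multiplied by a power of $w$, gives $e\in\GL_N(\C[w])$ and
  $0\leq k\leq N$ such that the first $k$ rows of $eX_1[a]$ are linearly
  independent over $\C(w)$ and the others are zero.  The first $k$
  columns of $Y_1[a]e^{-1}$ must then vanish.  Set
  $g'=\diag(1_k,t^{-1}1_{N-k})\,eg$.  Both $g'X$ and
  \[
    t^{m-1}Y(g')^{-1}=Y_1e^{-1}\diag(t^{-1}1_k,1_{N-k})
  \]
  are regular, contrary to the choice of $m$.
\end{proof}

Recall the algebraic form of Birkhoff factorization \cite{HM}.  Every
$M\in\GL_N(\C[w,w^{-1}])$ can be written as
\begin{equation}\label{eq:birkhoff}
  M=M_-\diag(w^{\kappa_1},\dots,w^{\kappa_N})M_+,\qquad
  M_-\in\GL_N(\C[w^{-1}]),\quad M_+\in\GL_N(\C[w]).
\end{equation}
The integers $\kappa_j$, called the \emph{partial indices} of $M$, are
unique apart from their order, which may be chosen at will.

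\begin{definition}
  A \emph{frame} is a pair $(g_+,g_-)$ with $g_+\in\GL_N(\bL[w])$ and
  $g_-\in\GL_N(\bL[w^{-1}])$ such that $T=g_-g_+^{-1}\in\cK_a$.  Its
  \emph{indices} are the partial indices of $T[a]$.  It is
  \emph{normalized} if $T[a]=\diag(w^{\kappa_1},\dots,w^{\kappa_N})$.
\end{definition}

The determinants of $g_\pm$ lie in $\bL$, so the indices of a frame sum
to zero.  If $T[a]$ is factored as in \eqref{eq:birkhoff}, then
$(M_+g_+,M_-^{-1}g_-)$ is a normalized frame.  Passing to it does not
change the indices, the coset $\cK_ag_+$, or the integer
$\ord_a\det g_+$.

The next lemma shows that bounds on the exponents of a pair give bounds
on the indices.  In geometric terms a frame describes a family of vector
bundles on the projective line, and the proof uses elementary
modifications in the manner of Langton \cite{La}.

\begin{lemma}\label{lem:bounded}
  Suppose that $X$ has exponents in $[0,d]$, that $Y$ has exponents in
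  $[-d,0]$, and that $YX$ is regular.  Then there is a frame $(g_+,g_-)$
  with indices in $[-d,d]$ such that $g_+$ clears $(Y,X)$.
\end{lemma}

\begin{proof}
  By Lemma~\ref{lem:clear}, some $g_+\in\GL_N(\bL[w])$ clears $(Y,X)$,
  and some $g_-\in\GL_N(\bL[w^{-1}])$ clears $(g_+,g_+^{-1})$.  The
  latter says that $(g_+,g_-)$ is a frame.  Fix $m$ so that $t^mg_+$ and
  $t^mg_+^{-1}$ are regular.  Append the columns of $t^m1_N$ to $X$ and
  its rows to $Y$.  The enlarged pair, still written $(Y,X)$, obeys the
  same bounds on exponents and is cleared by $g_+$.  Call a frame
  \emph{admissible} if its first member clears this pair.  For every
  admissible frame $(g_+,g_-)$, the integer $\nu=\ord_a\det g_+$ lies in
  $[-mN,mN]$.

  Observe that if $(g_+,g_-)$ is normalized and
  $J=\diag(t^{\pm1},1,\dots,1)$, then $(Jg_+,Jg_-)$ is again a frame.
  This is because the off-diagonal entries of $T$ are divisible by $t$,
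  so that $JTJ^{-1}$ is regular, and it has the same determinant as $T$.

  Take a normalized admissible frame with $\nu$ least, and suppose that
  some index, say $\kappa_1$, exceeds $d$.  In the identity
  \[
    (g_-X)[a]=T[a]\,(g_+X)[a],
  \]
  the left side has exponents at most $d$, while $(g_+X)[a]$ has
  non-negative exponents.  Hence the first row of $(g_+X)[a]$ is zero.
  With $J=\diag(t^{-1},1,\dots,1)$, the frame $(Jg_+,Jg_-)$ is then
  admissible and has smaller $\nu$, a contradiction.  So there are
  admissible frames with all indices at most $d$.

  Among these, take a normalized one with $\nu$ greatest, and suppose
  that some index, say $\kappa_1$, is less than $-d$.  The matrix
  $Yg_-^{-1}=Yg_+^{-1}T^{-1}$ is regular, and
  \[
    (Yg_+^{-1})[a]=(Yg_-^{-1})[a]\,T[a].
  \]
  The left side has exponents at least $-d$, while $(Yg_-^{-1})[a]$ has
  non-positive exponents.  Hence the first column of $(Yg_+^{-1})[a]$ is
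  zero.  With $J=\diag(t,1,\dots,1)$, the frame $(Jg_+,Jg_-)$ is
  admissible and has larger $\nu$.  This is a contradiction once its
  indices are shown to be at most $d$.

  The matrix $M=(JTJ^{-1})[a]$ is lower triangular with diagonal entries
  $w^{\kappa_j}$.  If it had a partial index greater than $d$, the
  corresponding row $\xi$ of $M_-^{-1}$ in a Birkhoff factorization of
  $M$ would be nonzero with non-positive exponents, and all exponents of
  $\xi M$ would exceed $d$.  But if $\xi_j$ is the last nonzero entry of
  $\xi$, then the $j$th entry of $\xi M$ is $\xi_jw^{\kappa_j}$, which is
  nonzero and has exponents at most $d$.
\end{proof}

Each factor of $D$ can now be used to shrink the range of the indices by
one at both ends.

\begin{lemma}\label{lem:word}
  If the frame $(g_+,g_-)$ has indices in $[-k,k]$, then there are
  $h_0,\dots,h_k\in\GL_N(\bL)$ such that
  \[
    g_+\in\cK_a\,h_kDh_{k-1}D\cdots Dh_0 .
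  \]
\end{lemma}

\begin{proof}
  The proof is by induction on $k$, and the frame may be assumed to be
  normalized.

  If $k=0$, then $T[a]=1$.  Let $h_0=g_+|_{w=0}$ and
  $u_\pm=g_\pm h_0^{-1}$, so that $u_-=Tu_+$ and $u_+|_{w=0}=1$.  If
  $u_+$ had a pole of order $m>0$ at $a$, then
  $(t^mu_+)[a]=(t^mu_-)[a]$ would be nonzero.  This is impossible, since
  the left side has only positive exponents and the right side has no
  positive exponents.  So $u_+$ is regular, and since $\det u_+=1$, it
  belongs to $\cK_a$.

  Now let $k\geq1$.  There are subsets $I_+,I_-$ of $\{1,\dots,N\}$, each
  with $s$ elements, whose indicator functions $\chi_+,\chi_-$ satisfy
  \begin{equation}\label{eq:shift}
    \kappa_j':=\kappa_j-\chi_+(j)+\chi_-(j)\in[-k+1,k-1]
    \qquad\text{for all }j.
  \end{equation}
  To see this, let $n_\pm$ be the number of indices equal to $\pm k$,
  and suppose that $n_+\geq n_-$, the other case being symmetric.  As
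  the indices sum to zero, at least $n_+$ of them are negative.  Put in
  $I_+$ the positions where $\kappa_j=k$.  Put in $I_-$ exactly $n_+$
  positions where $\kappa_j<0$, including all those where
  $\kappa_j=-k$.  These sets are disjoint, so $n_+\leq s$.  Finally add
  the same $s-n_+$ unused positions to both, which is possible because
  $s+n_+\leq N$.

  Let $P_\pm$ be a permutation matrix moving the rows labeled by $I_\pm$
  to the first $s$ places.  For an $N\times N$ complex matrix $Z$, set
  \[
    f_+=P_+g_+,\qquad f_-=(1+tZ)P_-g_- .
  \]
  Whatever the choice of $Z$, the matrix $T'=Df_-f_+^{-1}D^{-1}$ is in
  $\cK_a$, and
  \begin{equation}\label{eq:newT}
    T'[a]=P_-\diag(w^{\kappa_1'},\dots,w^{\kappa_N'})P_+^{-1}.
  \end{equation}
  Let $h$ be the matrix over $\bL$ formed from the first $s$ rows of
  $f_-|_{w=\infty}$ and the last $N-s$ rows of $f_+|_{w=0}$.  Its
  determinant is a polynomial in the entries of $Z$ with coefficients in
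  $\bL$.  This polynomial is not zero, since a suitable $Z$ with entries
  in $\bL$ makes $f_-|_{w=\infty}$ equal to the invertible matrix
  $f_+|_{w=0}$.  Because $\C$ is infinite, a complex $Z$ can therefore be
  chosen with $h\in\GL_N(\bL)$.

  With blocks as in \eqref{eq:D}, the lower left block of $f_+h^{-1}$
  vanishes at $w=0$, and the upper right block of $f_-h^{-1}$ vanishes at
  $w=\infty$.  Conjugation by $D$ multiplies upper right blocks by $w$
  and lower left blocks by $w^{-1}$, and preserves determinants.  Hence
  \[
    g_+'=Df_+h^{-1}D^{-1}\in\GL_N(\bL[w]),\qquad
    g_-'=Df_-h^{-1}D^{-1}\in\GL_N(\bL[w^{-1}]).
  \]
  Since $g_-'(g_+')^{-1}=T'$, these form a frame, with indices in
  $[-k+1,k-1]$ by \eqref{eq:shift} and \eqref{eq:newT}.  Moreover
  $g_+=P_+^{-1}D^{-1}g_+'Dh\in\cK_a\,g_+'Dh$.  The induction hypothesis
  applied to $(g_+',g_-')$ finishes the proof.
\end{proof}

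Lemmas~\ref{lem:bounded} and~\ref{lem:word} together give the local
result that is needed.

\begin{theorem}\label{thm:local}
  Suppose that $X$ has exponents in $[0,d]$, that $Y$ has exponents in
  $[-d,0]$, and that $YX$ is regular at $a$.  Then $(Y,X)$ is cleared at
  $a$ by a matrix $h_dDh_{d-1}D\cdots Dh_0$ with
  $h_0,\dots,h_d\in\GL_N(\bL)$.
\end{theorem}

\section{Unitary interpolation}
\label{sec:interp}

The matrices $h_j$ just obtained depend on $a$ and need not be unitary.
Both defects are remedied by interpolation.  Only the variable $z$
appears in this section.  Fix a finite nonempty set $\Omega\subset\Dp$.
For matrices over $\bL$, write $U\equiv h \bmod (z-a)^m$ if
$(z-a)^{-m}(U-h)$ is regular at $a$.

The first lemma is a form of strong approximation for the special
unitary group.  Its proof is modeled on that of the density of
polynomial loops in \cite[Section~3.5]{PS}.

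\begin{lemma}\label{lem:jets}
  Let $m\geq1$, and let $k_a\in\SL_N(\cO_a)$ be given for each
  $a\in\Omega$.  Then there is a unitary $V\in\SL_N(\C[z,z^{-1}])$ with
  $V\equiv k_a\bmod(z-a)^m$ for all $a\in\Omega$.
\end{lemma}

\begin{proof}
  Assume $N\geq2$, as otherwise $V=1$ will do.  Let
  $\cJ=\prod_{a\in\Omega}\cO_a/(z-a)^m\cO_a$, a finite dimensional
  algebra, and let $\pi:\C[z,z^{-1}]\to\cJ$ be the natural map, applied
  entrywise to matrices.  Regard $G=\SL_N(\cJ)$ as a real Lie group.  Its
  Lie algebra $\mathfrak g$ consists of the matrices over $\cJ$ with
  trace zero.  Since $\cJ$ is a finite product of local rings, $G$ is
  generated by the elementary matrices $1+ce_{jl}$, where $c\in\cJ$ and
  $e_{jl}$ is a matrix unit with $j\neq l$.  Thus $G$ is connected.  Let
  $\Gamma$ be the group of unitary elements of $\SL_N(\C[z,z^{-1}])$.
  The claim is that $\pi(\Gamma)=G$, and by connectedness it suffices to
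  show that $\pi(\Gamma)$ contains a neighborhood of $1$.

  The hermitian elements of $\C[z,z^{-1}]$ are mapped onto $\cJ$ by
  $\pi$.  For given $\alpha\in\cJ$, Hermite interpolation yields a
  polynomial $p$ with $\pi(p)=\alpha$ which vanishes to order at least
  $m$ at each of the points $1/\bar a$, $a\in\Omega$.  Then
  $\pi(p+p^*)=\alpha$.

  For $c\in\T$, $j\in\mathbb Z$ and a constant unitary matrix $W$,
  consider the curve in $\Gamma$ given by
  \[
    \gamma(\tau)=W\left[
      \begin{pmatrix}\cos\tau&cz^j\sin\tau\\
        -\bar cz^{-j}\sin\tau&\cos\tau\end{pmatrix}
      \oplus1_{N-2}\right]W^*,\qquad\tau\in\R .
  \]
  Here $\gamma(0)=1$ and
  $\gamma'(0)=W(cz^je_{12}-\bar cz^{-j}e_{21})W^*$.  The real span of
  these derivatives contains $p\,W(e_{12}-e_{21})W^*$ for every hermitian
  $p\in\C[z,z^{-1}]$ and every $W$.  The matrices $W(e_{12}-e_{21})W^*$
  span $\mathfrak{su}(N)$ over $\R$, this Lie algebra being simple, and
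  so they span the complex matrices of trace zero over $\C$.  By the last
  paragraph, the elements $\pi(\gamma'(0))$ therefore span $\mathfrak g$
  over $\R$.  Choose curves $\gamma_1,\dots,\gamma_\mu$ for which they
  form a basis.  By the inverse function theorem, the range of
  \[
    (\tau_1,\dots,\tau_\mu)\mapsto
    \pi\bigl(\gamma_1(\tau_1)\cdots\gamma_\mu(\tau_\mu)\bigr)
  \]
  contains a neighborhood of $1$ in $G$.
\end{proof}

Poles are handled with the Blaschke factors $b_a=(z-a)/(1-\bar az)$.
These satisfy $|b_a|^2=1$ and $\ord_ab_a=1$, and have no other zeros or
poles in $\Dp$.

\begin{lemma}\label{lem:unitary}
  Let $\beta=\prod_{a\in\Omega}b_a^{\nu_a}$ with $\nu_a\in\mathbb Z$, and
  for each $a\in\Omega$ let $h_a\in\GL_N(\bL)$ have determinant $\beta$.
  Then for every $m\geq1$ there is a unitary $U\in\GL_N(\bL)$ with
  determinant $\beta$ such that $U\equiv h_a\bmod(z-a)^m$ for all
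  $a\in\Omega$, and such that $U$ and $U^{-1}$ are regular on
  $\Dp\setminus\Omega$.
\end{lemma}

\begin{proof}
  The Smith normal form over the discrete valuation ring $\cO_a$ gives
  \[
    h_a=k_a\diag(b_a^{\mu_{a1}},\dots,b_a^{\mu_{aN}})\,k_a',\qquad
    k_a,k_a'\in\GL_N(\cO_a),
  \]
  with integers $\mu_{aj}$ satisfying $\sum_j\mu_{aj}=\nu_a$.  Let
  $\Theta$ be the product over $a\in\Omega$ of these diagonal matrices.
  It is unitary, has determinant $\beta$, and together with its inverse
  is regular on $\Dp\setminus\Omega$.  The factors of $\Theta$ coming
  from points other than $a$ lie in $\GL_N(\cO_a)$, so after changing
  $k_a$, one has $h_a=k_a\Theta k_a'$.  Then $\det k_a\det k_a'=1$, and
  moving a diagonal element of $\GL_N(\cO_a)$ across $\Theta$ makes both
  determinants equal to $1$.  By Lemma~\ref{lem:jets} there are unitary
  $V,V'\in\SL_N(\C[z,z^{-1}])$ congruent to $k_a,k_a'$ modulo
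  $(z-a)^{m'}$ for all $a\in\Omega$, where $m'=m+\max|\mu_{aj}|$.  Take
  $U=V\Theta V'$.
\end{proof}

\section{A two square factorization theorem}
\label{sec:main}

The pieces are now assembled.  They show that on $\T^2$, allowing
denominators never saves a row.

\begin{theorem}\label{thm:nodenom}
  Let $Q$ be an $n\times n$ trigonometric polynomial of degree at most
  $d$ in $w$, and suppose that $Q=X^*X$ for an $N\times n$ matrix $X$
  over $\C(z,w)$.  Then $Q=F^*F$ for an $N\times n$ analytic polynomial
  $F$ of degree at most $2d$ in $w$.
\end{theorem}

\begin{proof}
  By Theorem~\ref{thm:cassels}, $X$ may be taken to be a matrix over
  $\bL[w]$ with exponents in $[0,d]$.  Let $\Omega$ be the finite set of
  points of $\Dp$ at which $X$ or $X^*$ fails to be regular.  If it is
  empty, then $X$ is a trigonometric polynomial by
  Lemma~\ref{lem:circle}, and multiplying by a power of $z$ gives $F$.
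  So assume that $\Omega$ is not empty.  For each $a\in\Omega$,
  Theorem~\ref{thm:local} provides
  \[
    g_a=h_{d,a}D\,h_{d-1,a}D\cdots D\,h_{0,a},\qquad
    h_{j,a}\in\GL_N(\bL),
  \]
  which clears $(X^*,X)$ at $a$.  Note that $D$ is the same for all $a$.

  First the determinants are made independent of $a$.  Put
  $\beta_j=\prod_{a\in\Omega}b_a^{\nu_{j,a}}$, where
  $\nu_{j,a}=\ord_a\det h_{j,a}$.  Fix $a$, and for $j=0,\dots,d$ in
  turn, set
  \[
    \delta=\diag(\beta_j/\det h_{j,a},1,\dots,1)\in\GL_N(\cO_a),
  \]
  replace $h_{j,a}$ by $\delta h_{j,a}$, and if $j<d$, replace
  $h_{j+1,a}$ by $h_{j+1,a}\delta^{-1}$.  The integers $\nu_{j,a}$ are
  unaffected.  As $\delta$ commutes with $D$, the product $g_a$ changes
  only at the last step, and then by a left factor from $\cK_a$.  So
  $g_a$ still clears $(X^*,X)$ at $a$, and now $\det h_{j,a}=\beta_j$.

  Given $m\geq1$, apply Lemma~\ref{lem:unitary} for each $j$ to the
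  family $(h_{j,a})_{a\in\Omega}$.  Call the resulting matrices $U_j$,
  and set
  \[
    U=U_dD\,U_{d-1}D\cdots D\,U_0 .
  \]
  Then $U$ is unitary, has exponents in $[0,d]$, and $U$ and $U^{-1}$ are
  regular on $\Dp\setminus\Omega$.  Let $a\in\Omega$.  On writing
  $U_j=h_{j,a}+(U_j-h_{j,a})$ and expanding, $Ug_a^{-1}-1$ becomes a sum
  of products, each having at least one factor $U_j-h_{j,a}$, with all
  the other factors independent of $m$.  Thus if $m$ is large enough,
  $Ug_a^{-1}$ is regular at $a$ for every $a\in\Omega$.  Its determinant
  is $1$, so $U\in\cK_ag_a$, and $U$ clears $(X^*,X)$ at $a$.

  Let $F=UX$, so that $F^*=X^*U^{-1}$ and $F^*F=Q$.  Both $F$ and $F^*$
  are regular on $\Omega$ by what was just shown, and on
  $\Dp\setminus\Omega$ since each of their factors is.  By
  Lemma~\ref{lem:circle}, $F$ is a trigonometric polynomial.  Its
  exponents lie in $[0,2d]$, and multiplying it by a power of $z$ makes
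  it analytic.
\end{proof}

\begin{theorem}\label{thm:main}
  Let $Q$ be a positive $n\times n$ trigonometric polynomial of degree
  $(d_1,d_2)$ and rank $r$.  Then $Q=F^*F$ for an $(r+1)\times n$
  analytic polynomial $F$ of degree at most $2d_2$ in $w$.  In
  particular, $Q$ is a sum of two hermitian squares of $n\times n$
  analytic polynomials of degree at most $2d_2$ in $w$.
\end{theorem}

\begin{proof}
  Apply Theorem~\ref{thm:nodenom} to the factorization from
  Lemma~\ref{lem:field}.  Since $r+1\leq2n$, the matrix $F$ can be padded
  with zero rows and cut into two $n\times n$ blocks.
\end{proof}

By symmetry, the degree may instead be bounded by $2d_1$ in $z$.  The
next result shows that neither constant in the theorem can be improved.
For $d=1$ and $n\geq4$, part (ii) follows from the example in
\cite[Section~2.2]{DKMV}.

\begin{theorem}\label{thm:sharp}
  \leavevmode
  \begin{enumerate}
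  \item[(i)] For $1\leq r\leq n$, there is a positive $n\times n$
    trigonometric polynomial of rank $r$ which is not $F^*F$ for any
    analytic polynomial $F$ with $r$ rows.
  \item[(ii)] For $d\geq1$ and $n\geq3$, there is a positive $n\times n$
    trigonometric polynomial $Q$ of degree $(1,d)$ such that every
    analytic polynomial $F$ with $Q=F^*F$ has degree at least $2d$ in
    $w$.
  \end{enumerate}
\end{theorem}

\begin{proof}
  For (i), let $q=5+z+z^{-1}+w+w^{-1}$ and $Q=\diag(q,1_{r-1},0_{n-r})$.
  If $Q=F^*F$ and $F$ has $r$ rows, the determinant $p$ of its first $r$
  columns satisfies $|p|^2=q$.  After dividing by a monomial, $p$ is an
  analytic polynomial divisible by neither $z$ nor $w$.  It then has the
  same degree as $|p|^2$, so $p=p_{00}+p_{10}z+p_{01}w+p_{11}zw$.  The
  coefficients of $zw$ and $zw^{-1}$ in $q$ give
  $\bar p_{00}p_{11}=\bar p_{01}p_{10}=0$.  So $p$ has at most two terms
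  and $|p|^2$ at most three, while $q$ has five.

  For (ii) it is enough to take $n=3$, since zero rows and columns can be
  added.  Let $p=1+z$ and $\rho=1+|p|^2=3+z+z^{-1}$.  Set
  \[
    P=\begin{pmatrix}1&w^d&p^*w^{-d}\\0&pw^d&-w^{-d}\end{pmatrix},
    \qquad
    Q=P^*P=\begin{pmatrix}1&w^d&p^*w^{-d}\\ w^{-d}&\rho&0\\
      pw^d&0&\rho\end{pmatrix}.
  \]
  Then $Q$ is positive and has degree $(1,d)$.  Suppose that $Q=F^*F$,
  where $F$ is analytic with columns $f_1,f_2,f_3$ and has degree less
  than $2d$ in $w$.  The column with entries $\rho,-w^{-d},-pw^d$ is
  annihilated by $P$, hence by $Q$, and hence by $F$.  That is,
  \[
    \rho f_1=w^{-d}f_2+pw^df_3 .
  \]
  The first term on the right has exponents less than $d$, and the second
  has exponents at least $d$.  As $\rho$ does not involve $w$, it follows
  that $w^{-d}f_2=\rho g$, where $g$ is the part of $f_1$ with exponents
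  less than $d$.  Therefore $\rho=f_2^*f_2=\rho^2g^*g$, so $1/\rho=g^*g$
  is a trigonometric polynomial.  This is false, since $\rho$ is not a
  monomial.
\end{proof}

Whether the extra row is needed can be read off from the determinant.

\begin{corollary}
  Let $Q$ be a positive $n\times n$ trigonometric polynomial in two
  variables whose determinant is not identically zero.  Then $Q$ is the
  hermitian square of an $n\times n$ analytic polynomial if and only if
  $\det Q$ is the hermitian square of a scalar analytic polynomial.  This
  holds in particular when $\det Q$ is constant.
\end{corollary}

\begin{proof}
  Necessity follows by taking determinants.  For sufficiency, use the
  second part of Lemma~\ref{lem:field} and Theorem~\ref{thm:nodenom}.
\end{proof}

\begin{corollary}
  Every non-negative element of
  $\R[x_1,y_1,x_2,y_2]/(x_1^2+y_1^2-1,\,x_2^2+y_2^2-1)$ is a sum of four
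  squares, and the Pythagoras number of this ring is $4$.
\end{corollary}

\begin{proof}
  This is the ring of hermitian scalar trigonometric polynomials.  Taking
  real and imaginary parts of the two factors in Theorem~\ref{thm:main}
  gives four squares.  The fraction field is $\R(x,y)$, and by \cite{CEP}
  the non-negative element $1-3x^2y^2+x^4y^2+x^2y^4$ is not a sum of three
  squares in that field.  Multiplying it by the square of a denominator
  gives a non-negative element of the ring which needs four.
\end{proof}

The last corollary concerns a question from wavelet theory, recorded for
example in \cite{Sk}: can a unit vector of trigonometric polynomials in
several variables be extended to a unitary matrix of trigonometric
polynomials?  In two variables, with complex coefficients, it can.

\begin{corollary}
  Let $V$ be an $N\times k$ trigonometric polynomial in two variables with
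  $k<N$ and $V^*V=1$.  Then $V$ forms the first $k$ columns of a unitary
  $N\times N$ trigonometric polynomial.
\end{corollary}

\begin{proof}
  By Witt's theorem, an isometry between subspaces of the hermitian space
  $\bE^N$ extends to the whole space.  Hence there is an
  $(N-k)\times N$ matrix $X$ over $\bE$ such that $(V\ \ X^*)$ is unitary,
  and so $1-VV^*=X^*X$.  Theorem~\ref{thm:nodenom} gives a polynomial $F$
  of the same size as $X$ with $VV^*+F^*F=1$.  Thus the square matrix
  $(V\ \ F^*)$ is unitary.
\end{proof}

\section{Conclusion}

The proof gives no estimate for the degree in $z$.  That degree depends
on the position and order of the poles of the rational factor, and on
the number of rotations needed in Lemma~\ref{lem:jets}.  By \cite{Sch05},
any estimate must involve more than the degree of $Q$.  It would be
useful to have one in terms of the poles, along with a practical
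procedure for the interpolation step.

The substitution \eqref{eq:cayley} carries Theorem~\ref{thm:main} over to
the plane.  Let $P$ be an $n\times n$ matrix over $\C[x,y]$ which is
positive semidefinite on $\R^2$, with degree at most $2e$ in $x$ and $2d$
in $y$.  By \eqref{eq:cayley2} and its analogue for $x$, the function
$(1+x^2)^{-e}(1+y^2)^{-d}P$ is a positive trigonometric polynomial of
degree at most $(e,d)$.  Factor it as $F^*F$, and put
$G=(x+i)^{m+e}(y+i)^{2d}F$ with $m$ large.  Then $G$ is a matrix over
$\C[x,y]$ with at most $n+1$ rows, and
\[
  (1+x^2)^m(1+y^2)^dP=G^*G .
\]
For $n=1$ this is Hilbert's theorem that a non-negative polynomial on the
plane is a sum of four squares of rational functions, now with
denominators that are products of powers of $1+x^2$ and $1+y^2$.

Some questions remain.  The examples forcing degree $2d_2$ have size at
least $3$, and it is not decided here whether a scalar polynomial is
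always a sum of two hermitian squares of degree $d_2$ in $w$.  Also, the
theorem of \cite{DKMV} holds on every nonsingular compact real affine
surface, while the argument above relies on the product structure of the
torus.  It would be interesting to know if the number of squares is
bounded on the other surfaces as well, beginning with the sphere.

\end{document}
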